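# Sewing and propagation of conformal blocks without a convergence hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gui proved that sewing commutes with propagation of conformal blocks, provided that the sewing converges. We remove this proviso for strongly finitely generated vertex operator algebras in two settings: in genus one for every finitely generated module, and in every genus for the vacuum blocks of a unitary algebra. We assume neither $C_2$-cofiniteness, nor the quasi-lisse condition, nor rationality. Examples show that the first result fails without finite generation and the second fails without unitarity. On the way we prove the Carpi–Kawahigashi–Longo–Weiner strong locality conjecture for all strongly finitely generated unitary vertex operator algebras.

## 1. Introduction

Throughout, $V=\bigoplus_{n\ge0}V(n)$ is a vertex operator algebra (VOA) with $V(0)=\mathbb C\mathbf 1$, conformal vector $\nu\ne0$ and central charge $c$. As in [G1], a module $M=\bigoplus_{n\ge 0}M(n)$ is admissible with finite-dimensional graded pieces. Its grading operator is $\widetilde L_0$, and $L_0$ need not be diagonalizable. Gradings of unitary modules are taken to be orthogonal.

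We call $V$ *strongly finitely generated* if it is spanned by the vectors $a^1_{(-n_1)}\cdots a^r_{(-n_r)}\mathbf 1$, where $n_i\geq1$ and the $a^i$ lie in a fixed finite set.

### Gui's theorem

Let $\widetilde C$ be a compact Riemann surface with marked points $x_1,\dots,x_k$, at least one on each component. These points carry local coordinates and modules $W_i$. Put $W=W_1\otimes\dots\otimes W_k$.

Further points $x_j',x_j''$, for $1\le j\le J$, carry a module $M_j$ and its contragredient. Their local coordinates $\xi_j,\varpi_j$ map neighbourhoods of these points, the *sewing discs*, onto discs of radii $r_j,\rho_j$. The sewing discs are disjoint and contain no $x_i$.

Let $\phi$ be a conformal block for these data, and let $\iota_{j,n}\in M_j(n)\otimes M_j(n)^*$ be the identity. The sewing of $\phi$ is the formal series
$$\mathcal S\phi(w)=\sum_{n_1,\dots,n_J\ge0}\phi(w\otimes\iota_{1,n_1}\otimes\dots\otimes\iota_{J,n_J})\,q_1^{n_1}\cdots q_J^{n_J},\qquad w\in W.$$
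Write $\wr^n$ for $n$-fold propagation. Consider the following two statements.

**(H)** For every $w\in W$, the series $\mathcal S\phi(w)$ converges absolutely for $|q_j|<r_j\rho_j$.

**(C)** Let $n\ge0$ and $w\in W$, and let $v^1,\dots,v^n$ be sections of the sheaf of VOAs on open sets disjoint from the sewing discs. Then $\mathcal S{\wr^n}\phi(v^1,\dots,v^n,w)$ converges absolutely and locally uniformly, for $0<|q_j|<r_j\rho_j$ and distinct unmarked insertion points, and
$$\mathcal S{\wr^n}\phi(v^1,\dots,v^n,w)={\wr^n}\mathcal S\phi(v^1,\dots,v^n,w).$$

Gui's main theorem [G1, Theorem 9.1] says that (H) implies (C).

### What was known

The hypothesis (H) had been established in the following cases.

* **$C_2$-cofinite $V$.** Zhu [Z] treated genus one. Gui [G2] and Gui–Zhang [GZ] treated all genera.
* **Genus zero.** Huang treated $C_1$-cofinite modules; see the survey [Hu].
* **Genus one without $C_2$-cofiniteness.** Zhu's differential equations extend to quasi-lisse algebras [AK]; see also [QL]. Recently Hou, Li and Zhu [HLZ] proved convergence for affine vertex algebras at arbitrary level.
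* **Higher genus without $C_2$-cofiniteness.** There are results for particular models, such as free fields and the Virasoro blocks of Liouville theory [Lv]. Henriques and Tener [HT2] construct bounded genus-zero operators for every conformal net. As Section 6 explains, these give convergence for vacuum blocks of those unitary VOAs that are known to be strongly local.

Strong locality of all unitary VOAs is Conjecture 8.18 of [CKLW]. It has been verified for many families, for instance in [CKLW, CTW]. Equivalent conditions are given in [HT3].

### New results

Suppose the $M_j$ are unitary. Let $\|\phi_w\|_{\mathbf m,\mathbf n}$ be the norm of the functional $\phi(w\otimes\cdot)$ on $\bigotimes_jM_j(m_j)\otimes M_j(n_j)^*$. Call $w$ *tame* if
$$\sup_{\mathbf m,\mathbf n}\ \|\phi_w\|_{\mathbf m,\mathbf n}\prod_js_j^{m_j}t_j^{n_j}<\infty\qquad\text{whenever }0<s_j<r_j,\ 0<t_j<\rho_j .$$

**Theorem 1.** *Let $V$ be strongly finitely generated. Then (C) holds for every conformal block $\phi$, with no convergence hypothesis, in each of the following cases.*

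*(a) Genus one. The surface $\widetilde C=\mathbb P^1$ is sewn along $0,\infty$ with coordinates $z,1/z$, all $W_i$ equal $V$, and $M_1$ is any finitely generated module.*

*(b) Every genus. The algebra $V$ is unitary, $\widetilde C$ is a union of spheres, and all $W_i$ and $M_j$ equal $V$. The sewing pattern and the local coordinates are arbitrary.*

*For general surfaces and modules, it is enough to test generators:*

*(c) Let $V$ be unitary, let the $M_j$ be finitely generated and unitary, and let every component of $\widetilde C$ contain a sewing point. If the $V^{\otimes k}$-module $W$ is generated by tame vectors, then (C) holds.*

Part (a) includes non-unitary algebras and logarithmic modules. Part (b) applies, for example, to the continuous families of unitary principal $W$-algebras of [KMP]. It follows from [HT2] and the next theorem. Let $P_N$ denote the projection onto degrees at most $N$.

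**Theorem 2.** *Let $V$ be unitary and strongly finitely generated. For every $v\in V(d)$ there is a constant $C_v$ such that*
$$\|P_NY(v,1)P_N\|\le C_vN^{d}\qquad(N\ge1).\tag{1.1}$$
*Moreover, $V$ is energy-bounded and strongly local.*

In particular, every $C_2$-cofinite unitary VOA defines a conformal net.

The hypothesis (H) cannot be removed from Gui's theorem in general.

**Theorem 3.** *Theorem 1(a) becomes false if either finite generation assumption is dropped. Theorem 1(b) becomes false, already in genus two, if "unitary" is replaced by "simple and self-dual", or if components of genus one are allowed.*

To my knowledge these three theorems are new. I do not claim unconditional convergence for blocks built from general intertwining operators.

The method uses no differential equations. We first construct norms in which all modes grow polynomially. This bounds eigenvalues, hence traces, and in the unitary case Hilbert space norms. A self-improving inequality then turns the polynomial bound into (1.1).

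## 2. Polynomial bounds without an inner product

In Sections 2–6, $V$ is strongly finitely generated. For $v$ of weight $d(v)$ write
$$Y(v,z)=\sum_k v_{(k)}z^{-k-1}=\sum_nv_nz^{-n-d(v)},$$
and extend $v\mapsto v_n$ linearly. The operator $v_n$ lowers degrees by $n$. We use the standard identities
$$[a_m,b_n]=\sum_{k\ge0}\binom{m+d(a)-1}{k}(a_{(k)}b)_{m+n},\tag{2.1}$$
$$(L_{-1}b)_n=-(n+d(b))\,b_n,\tag{2.2}$$
$$(a_{(-1)}b)_n=\sum_{m\le-d(a)}a_mb_{n-m}+\sum_{m>-d(a)}b_{n-m}a_m .\tag{2.3}$$
The vector $a_{(k)}b$ has weight $d(a)+d(b)-k-1$.

Strong generation gives a finite set $G$ of homogeneous vectors of positive weight with the following property.

**(G)** For $d>0$, the space $V(d)$ is spanned by elements of $G$ and by vectors $L_{-1}b$ and $a_{(-1)}b$, where $a,b$ are homogeneous with weights in $[1,d-1]$.

Let $M$ be a module and $N\ge2$. For an operator $X$ on $M$, write $\overline X=P_NXP_N$, acting on $P_NM$. A *monomial of weight $D$* is a possibly empty product $\overline{a^1_{m_1}}\cdots\overline{a^r_{m_r}}$ with $a^i\in G$ and $\sum d(a^i)=D$. The *mass* of a linear combination is the sum of the absolute values of its coefficients.

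**Lemma 4.** *For homogeneous $v$ there is $\kappa$ such that, for all $n$ and all $N\geq2$, the operator $\overline{v_n}$ is a linear combination of monomials of weight at most $d(v)$, with mass at most $N^\kappa$.*

*Proof.* We may assume $|n|\le N$, since otherwise $\overline{v_n}=0$. Induct on $d(v)$ using (G). The cases $v=\mathbf 1$ and $v\in G$ are trivial, and (2.2) handles $L_{-1}b$. Rewrite (2.3) as
$$(a_{(-1)}b)_n=\sum_{m<0}a_mb_{n-m}+\sum_{m\ge0}b_{n-m}a_m-\sum_{-d(a)<m<0}[a_m,b_{n-m}].$$
In each product in the first two sums, the intermediate degree is at most the final degree or the initial degree. So the truncation of the product is the product of the truncations. At most $2N+1$ of these products are nonzero. By (2.1), the last sum is a fixed combination of modes of vectors of smaller weight. The induction hypothesis therefore applies to every term. ∎

**Proposition 5.** *Let $M$ be finitely generated. There are $N_0\geq2$ and norms $\|\cdot\|_N$ on $P_NM$, for $N\ge N_0$, such that (i) and (ii) hold for the associated operator norms. Statement (iii) also holds.*

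*(i) For each $v\in V$ there is $\kappa$ with $\|\overline{v_n}\|_N\le N^\kappa$ for all $n$ and $N$.*

*(ii) For each homogeneous module endomorphism $A$ there is $\kappa$ with $\|\overline A\|_N\le N^\kappa$ for all $N$.*

*(iii) $\sum_n\dim M(n)\,t^n<\infty$ for $0<t<1$.*

The proof is a quantitative form of the spanning-set argument of Karel and Li [KL].

*Proof.* Choose $N_0\ge2$ such that $P_{N_0}M$ generates $M$, and let $\mathcal E$ be a homogeneous basis of $P_{N_0}M$. A *word* is an expression
$$x=b^1_{-n_1}\cdots b^r_{-n_r}e,\qquad b^i\in G,\quad n_i\ge1,\quad e\in\mathcal E.$$
Its *weight* is $\sum d(b^i)$ and its *degree* is $\deg e+\sum n_i$.

Fix $N\ge N_0$, and let $R\ge1$ be a number to be chosen below. Let $\mathcal B_D$ be the absolutely convex hull of the vectors $R^{-D'}x$, where $x$ is a word of weight $D'\le D$ and degree at most $N$. We claim that
$$\overline{a_m}\,\mathcal B_D\subset R^{d(a)}\mathcal B_{D+d(a)}\qquad(a\in G,\ m\in\mathbb Z).\tag{2.4}$$

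Induct on $s=D+d(a)$. By the induction hypothesis, every monomial of weight at most $s-1$ maps $\mathcal E$ into $R^{s-1}\mathcal B_{s-1}$. It suffices to show that $\overline{a_m}x\in R^s\mathcal B_s$ for each word $x$ of weight exactly $D$ and degree at most $N$.

If $m<0$, then $\overline{a_m}x$ is zero or a word of weight $s$ and degree at most $N$. If $m>N$, it is zero. If $0\le m\le N$, then
$$a_mx=b^1_{-n_1}\cdots b^r_{-n_r}a_me+\sum_{i=1}^rb^1_{-n_1}\cdots[a_m,b^i_{-n_i}]\cdots b^r_{-n_r}e .$$
The vector $a_me$ is a combination of elements of $\mathcal E$, with mass at most a constant $C_0$. So the first term lies in $C_0R^{s-1}\mathcal B_{s-1}$.

In the other terms, all intermediate degrees are at most $N$, so every operator may be replaced by its truncation. By (2.1) and Lemma 4, the truncated commutator is a combination of monomials of weight at most $d(a)+d(b^i)-1$. Its mass is at most $N^{\kappa_0}$, where $\kappa_0$ depends only on $V$ and $G$. Hence each of these $r\le N$ terms lies in $N^{\kappa_0}R^{s-1}\mathcal B_{s-1}$. The choice
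$$R=C_0+N^{\kappa_0+1}$$
is independent of $s$ and closes the induction.

Applying (2.4) for all $N$ shows that the words span a submodule, which must be $M$. Only finitely many words have degree at most $N$. Thus $\bigcup_D\mathcal B_D$ is the unit ball of a norm on $P_NM$. In this norm $\|\overline{a_m}\|_N\le R^{d(a)}$ for $a\in G$, and Lemma 4 gives (i).

For (ii), write each $Ae$ as a fixed combination of words, of weight at most $D_A$ say. Since $A$ commutes with all modes, $\|\overline A\|_N\le CR^{D_A}$.

For (iii), exchange two adjacent letters in a word of weight $D$. By (2.1), Lemma 4 and (2.4), this changes the word by a combination of words of weight less than $D$. So the words whose letters are in a fixed order span $M$. Therefore
$$\sum_n\dim M(n)\,t^n\le|\mathcal E|\prod_{n\ge1}(1-t^n)^{-|G|}.\qquad∎$$

**Corollary 6.** *Let $V$ and $M$ be unitary, with $M$ finitely generated. For each $v\in V$ there is $\kappa$ such that $\|P_Nv_nP_N\|\le N^\kappa$ in the Hilbert space norm, for all $n$ and all $N\ge2$.*

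*Proof.* We may assume $N\ge N_0$. The adjoint of $v_n$ is $(v^*)_{-n}$, where $v^*=e^{L_1}(-1)^{L_0}\Theta v$ and $\Theta$ is the PCT operator. So $\|\overline{v_n}\|^2$ is an eigenvalue of $\overline{(v^*)_{-n}}\;\overline{v_n}$. An eigenvalue is bounded by the operator norm for any norm on the space. Apply Proposition 5(i). ∎

Take $M=V$ and use orthogonality of the grading. This gives
$$\|v_nx\|\le C(1+|n|)^\kappa\|(1+L_0)^\kappa x\|\qquad(x\in V),$$
so a unitary $V$ is energy-bounded.

## 3. Genus one: proof of Theorem 1(a)

Write $M=M_1$. The sewing discs are disjoint, so $r_1\rho_1\le1$. Changing the coordinates at the $x_i$ only replaces $w$ by another vector, so we use the coordinates $z-x_i$.

By [G1, Corollaries 7.4 and 7.5], $\phi$ is the $k$-fold propagation of a block on $(\mathbb P^1;0,\infty)$. Such a block has the form $m\otimes m'\mapsto\langle Am,m'\rangle$, where $A:M\to\prod_nM(n)$ commutes with all modes. The component $A_l$ of $A$ that raises degrees by $l$ is a module endomorphism.

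The module endomorphism $B=L_0-\widetilde L_0$ preserves a finite-dimensional generating subspace, so it satisfies a polynomial equation. Since $[B,A_l]=-lA_l$, only finitely many $A_l$ are nonzero.

Suppose first that $k=1$. For homogeneous $v$,
$$\mathcal S\phi(v)=\sum_lx_1^{-l-d(v)}\sum_{n\ge0}\operatorname{tr}_{M(n)}(A_lv_l)\,q^n .$$
Apply Proposition 5 with $N=n+|l|+N_0$. It shows that every eigenvalue of $A_lv_l$ on $M(n)$ has modulus at most $N^\kappa$, with $\kappa$ independent of $n$. Hence
$$|\operatorname{tr}_{M(n)}(A_lv_l)|\le(n+|l|+N_0)^\kappa\dim M(n).$$
By Proposition 5(iii), the series converges for $|q|<1$. So (H) holds, and Gui's theorem gives (C).

For general $k$, the block $\phi$ is the $(k-1)$-fold propagation of a block with $k=1$. Statement (C) for that block, applied with arbitrary slightly smaller sewing discs, gives (H) for $\phi$. Gui's theorem again gives (C). ∎

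## 4. The scale-invariant bound

In Sections 4 and 5, $V$ is unitary, with Hilbert space completion $\mathcal H$.

Every homogeneous vector has the form $p+L_{-1}b+\nu_{(-1)}b'$ with $p$ primary. The primary vectors of each weight are stable under the antilinear involution $v\mapsto v^*$. We may therefore assume that the set $G$ in (G) consists of $\nu$ and of primary vectors $a$ with $(a_n)^*=a_{-n}$. Put $\Delta=\max_{a\in G}d(a)$.

### Standard facts

For $g\in C^\infty(S^1)$ put
$$v(g)=\sum_n\hat g(n)v_n,\qquad \hat g(n)=\frac1{2\pi}\int g(\theta)e^{-in\theta}d\theta,$$
and write $T(g)=\nu(g)$. Since $V$ is energy-bounded, these operators act continuously on the Fréchet space $\mathcal H^\infty=\bigcap_kD(L_0^k)$. They commute there when their test functions have disjoint supports. We use two further facts from [TL, §2], [CKLW, §3.2 and Proposition 6.4] and [FH].

**(F1)** For real $f$, the operator $T(f)$ is essentially self-adjoint on $\mathcal H^\infty$. The unitary group it generates restricts to a smooth one-parameter group on $\mathcal H^\infty$.

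**(F2)** For each $\gamma\in\mathrm{Diff}_+(S^1)$ there is a unitary $U_\gamma$ with $U_\gamma\mathcal H^\infty=\mathcal H^\infty$ such that, for $a\in G$,
$$U_\gamma a(g)U_\gamma^*=a\big(((\gamma')^{d(a)-1}g)\circ\gamma^{-1}\big)+\sigma .$$
Here $\sigma=0$ if $a$ is primary. For $a=\nu$,
$$\sigma=\frac c{48\pi}\int g\,\big(1-(\gamma')^2-2S\gamma\big)\,d\theta,$$
where $S\gamma$ is the Schwarzian derivative in the variable $\theta$.

Given a smooth $f>0$, put
$$\ell=\frac1{2\pi}\int\frac{d\theta}f,\qquad\gamma(\theta)=\frac1\ell\int_0^\theta\frac{dt}{f(t)}.$$
Then (F2) gives
$$U_\gamma T(f)U_\gamma^*=\frac{L_0}\ell+s(f),\qquad s(f)=\frac c{48\pi}\int\Big(f-\frac{f'^2}f\Big)d\theta-\frac c{24\ell}.\tag{4.1}$$
Since $1/\ell\le\max f$, we have
$$|s(f)|\le c\Big(\max f+\int\frac{f'^2}{f}\,d\theta\Big).\tag{4.2}$$

### Notation

Regard $\Phi(v)=Y(v,1)=\sum_nv_n$ as a sesquilinear form on $V$, and put $|v|_E=\|P_E\Phi(v)P_E\|$. This quantity is nondecreasing in $E$. Averaging $e^{i\theta L_0}\Phi(v)e^{-i\theta L_0}$ against $g$ gives
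$$\|P_Ev(g)P_E\|\le\|g\|_{L^1}\,|v|_E.\tag{4.3}$$

Below, $N\ge2$ is an integer, and constants $C$ do not depend on $N$. A *symbol of order $s$* is a function $f=f_N$ on $\mathbb Z$, supported in $|n|\le CN$, with $|f(n+1)-f(n)|\le CN^{s-1}$. Put $v[f]=\sum_nf(n)v_n$. Then
$$\|P_Ev[f]P_E\|\le CN^s|v|_E.\tag{4.4}$$
To see this, let $g=\sum f(n)e^{in\theta}$ and $\omega=1+N^2|1-e^{i\theta}|^2$. Parseval's identity gives $\int|g|^2\omega\le CN^{2s+1}$, while $\int\omega^{-1}\le C/N$. So $\|g\|_{L^1}\le CN^s$ by Cauchy–Schwarz, and (4.3) applies.

Define
$$\lambda(N)=\max\Big(N,\ \max_{a\in G}|a|_N^{1/d(a)}\Big).$$
By Corollary 6, $\lambda(N)\le N^\kappa$ for some $\kappa$. We shall prove that $\lambda(N)\le CN$.

### Step 1: the Virasoro field

We use the quantum energy inequality of [FH]. Let $h=(2N+1)^{-1}\sum_{|n|\le N}e^{in\theta}$. This function is real, $|h|\le1$, and $\int h'^2\le2\pi N$. Apply (4.1) and (4.2) to $f=2\pm h$. We get $2L_0\pm T(h)\ge-CN$, so $\|P_NT(h)P_N\|\le CN$. Since $P_N\Phi(\nu)P_N=(2N+1)P_NT(h)P_N$, it follows that
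$$|\nu|_N\le CN^2.\tag{4.5}$$

### Step 2: composite fields

We claim that
$$|v|_N\le C_v\,\lambda(2^dN)^d\qquad\text{for }v\in V(d).\tag{4.6}$$
Induct on $d$ using (G). The cases $v=\mathbf 1$ and $v\in G$ are clear. By (2.2), $\Phi(L_{-1}b)=[L_0,\Phi(b)]-d(b)\Phi(b)$. Thus $|L_{-1}b|_N\le(2N+d)|b|_N$, which settles this case.

Now let $v=a_{(-1)}b$. Let $\chi(m)$ equal $1$ for $m\le0$, equal $1-m/N$ for $0\le m\le N$, and vanish for $m\ge N$. By (2.3),
$$\Phi(v)=\sum_m\chi(m)a_m\Phi(b)+\sum_m(1-\chi(m))\Phi(b)a_m-\sum_{-d(a)<m<N}\chi(m)[a_m,\Phi(b)].$$
Multiply by $P_N$ on both sides.

* In the first sum only $|m|\le N$ contributes. The sum becomes $P_Na[\chi_1]P_{2N}\Phi(b)P_N$, where $\chi_1$ is a symbol of order $0$ equal to $\chi$ on $m\ge-N$.
* In the second sum only $0\le m\le N$ contributes. The sum becomes $P_N\Phi(b)P_Na[\chi_2]P_N$, where $\chi_2$ is a symbol of order $0$ equal to $1-\chi$ on $m\le N$.
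* In the third sum, $[a_m,\Phi(b)]=\sum_k\binom{m+d(a)-1}k\Phi(a_{(k)}b)$ by (2.1).

Using (4.4), we obtain
$$|v|_N\le C|a|_{2N}|b|_{2N}+C\sum_{k=0}^{d-1}N^{k+1}|a_{(k)}b|_N .$$
The induction hypothesis and $\lambda(N)\ge N$ give (4.6).

### Step 3: high frequencies gain half a power

This step adapts the commutator argument used for currents and the Virasoro field in [BS].

Fix a primary $a\in G$ of weight $d$. Let $g$ be a real symbol of order $0$, supported in $[N,7N]$ and equal to $1$ on $[2N,6N]$. Put $A=a[g]$. By (2.1),
$$[A,A^*]=\sum_{k=0}^{2d-1}(a_{(k)}a)[h_k],\qquad h_k(n)=\sum_mg(m)g(m-n)\binom{m+d-1}k .$$
Each $h_k$ is a symbol of order $k+1$. Put $K=6\cdot4^\Delta$. Then (4.4) and (4.6) give
$$\beta:=\|P_{6N}[A,A^*]P_{6N}\|\le C\sum_{k=0}^{2d-1}N^{k+1}\lambda(KN)^{2d-k-1}\le CN\lambda(KN)^{2d-1}.$$

The operator $A$ lowers degrees by at least $N$. Also $\|A^*x\|^2=\|Ax\|^2+\langle x,[A,A^*]x\rangle$. Hence, for $E\le6N$,
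$$\|AP_E\|^2\le\|P_{E-N}A\|^2=\|A^*P_{E-N}\|^2\le\|AP_{E-N}\|^2+\beta .$$
Since $P_E=0$ for $E<0$, seven iterations give
$$\|AP_{6N}\|^2\le7\beta\le CN\lambda(KN)^{2d-1}.\tag{4.7}$$

### Step 4: recovering all frequencies

Let $f(n)=\sin(\pi n/N)$ for $-5N\le n\le-3N$, and let $f(n)=0$ otherwise. This is a symbol of order $0$, and
$$\sum_nf(n)=0,\qquad\alpha:=\sum_nnf(n)=N\cot\frac\pi{2N}\ge\frac{N^2}2 .$$
Put $F=\nu[f]$. As $a$ is primary, $[L_n,a_{l-n}]=(dn-l)a_l$. If $|l|\le N$ and $f(n)\ne0$, then $g(l-n)=1$. Therefore
$$P_N[F,A]P_N=\sum_{|l|\le N}\sum_nf(n)(dn-l)\,P_Na_lP_N=d\alpha\,P_N\Phi(a)P_N .$$

The operator $F$ raises degrees by at least $3N$ and at most $5N$. So $P_NF=0$ and $FP_N=P_{6N}FP_N$. It follows that
$$d\alpha\,|a|_N\le\|AP_{6N}\|\,\|P_{6N}FP_{6N}\|.$$
The last factor is at most $CN^2$, by (4.4) and (4.5). With (4.7) this yields
$$|a|_N\le CN^{1/2}\lambda(KN)^{d-1/2}.\tag{4.8}$$

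### Step 5: iteration

Put $u(N)=\lambda(N)/N\ge1$ and $\eta=1-\frac1{2\Delta}<1$. By (4.5) and (4.8), there is $C\ge1$ with $u(N)\le Cu(KN)^\eta$ for all $N\ge2$. Iterate $j$ times and use the polynomial bound on $\lambda$:
$$u(N)\le C^{1/(1-\eta)}\,(K^jN)^{\kappa\eta^j}.$$
The last factor tends to $1$ as $j\to\infty$. Thus $u$ is bounded, and (4.6) gives (1.1). ∎

## 5. Strong locality

We now finish the proof of Theorem 2. The idea of passing to local energy bounds through diffeomorphism covariance is due to Carpi, Tanimoto and Weiner [CTW]. Their input is an energy bound of degree $d-1$. Ours is (1.1), so we give the whole argument.

**Lemma 7.** *Let $a\in V(d)$, $g\in C_c^\infty(-\pi,\pi)$ and $k=d+1$. For $\ell\ge1$ define $g_\ell(\theta)=g(\ell\theta)$ on $[-\pi,\pi]$. There is a constant $C$, independent of $\ell$, such that*
$$\|a(g_\ell)x\|\le C\ell^{d-1}\|(1+L_0/\ell)^{2k}x\|\qquad(x\in\mathcal H^\infty).$$

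*Proof.* Put $\Lambda=1+L_0/\ell$. Let $Q_0=P_\ell$, and let $Q_i=P_{2^i\ell}-P_{2^{i-1}\ell}$ for $i\ge1$. By (4.3) and (1.1),
$$\|Q_i\Lambda^{-k}a(g_\ell)\Lambda^{-k}Q_j\|\le C\,2^{-k(i+j)}\,\ell^{-1}(2^{i+j}\ell)^d .$$
Summing over $i$ and $j$ gives $\|\Lambda^{-k}a(g_\ell)\Lambda^{-k}\|\le C\ell^{d-1}$. The same bound holds for each derivative of $g$. Since $[\Lambda,a(g_\ell)]=\mathrm i\,a((g')_\ell)$, we have
$$a(g_\ell)\Lambda^{-2k}=\sum_{j=0}^k\binom kj\mathrm i^j\,\Lambda^{-k}a\big((g^{(j)})_\ell\big)\Lambda^{-k-j}.$$
Each term has norm at most $C\ell^{d-1}$. ∎

Let $I$ be the arc $(-\pi/2,\pi/2)$, and let $I'$ be the interior of its complement.

**Lemma 8.** *Let $a\in G$ and $\operatorname{supp}g\subset I$. There are a real smooth $f$ supported in $I$ and constants $C,k$ such that*
$$\|a(g)x\|\le C\|(1+T(f)^2)^kx\|\qquad(x\in\mathcal H^\infty).$$

*Proof.* Choose a smooth $h$ supported in $I$, with $0\le h\le1$, that equals $1$ on an open arc containing $0$ and $\operatorname{supp}g$. Put $f=h^2$. For $0<\delta<1$ put $f_\delta=\delta+(1-\delta)f$.

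We have $0<f_\delta\le1$ and $(f_\delta')^2/f_\delta\le4h'^2$. By (4.2), the numbers $s(f_\delta)$ are bounded uniformly in $\delta$.

Let $\ell\ge1$ and $\gamma$ be associated with $f_\delta$ as in (4.1). Near $\operatorname{supp}g$ we have $\gamma(\theta)=\theta/\ell$. So (F2) reads
$$U_\gamma a(g)U_\gamma^*=\ell^{1-d(a)}a(g_\ell)+\sigma,$$
with $\sigma$ bounded uniformly in $\delta$. Lemma 7 and (4.1) now give
$$\|a(g)x\|\le C\|(1+L_0/\ell)^{2k}U_\gamma x\|=C\|(1+T(f_\delta)-s(f_\delta))^{2k}x\|,$$
with $C$ independent of $\delta$.

Let $\delta\to0$ along a sequence for which $s(f_\delta)$ has a limit $s$. Since $T(f_\delta)=\delta L_0+(1-\delta)T(f)$ and $x\in\mathcal H^\infty$, the right side tends to $C\|(1-s+T(f))^{2k}x\|$. The spectral theorem completes the proof. ∎

For an open arc $O$, let $\mathcal A(O)$ be the von Neumann algebra generated by the closures of the operators $a(g)$, with $a\in G$ and $\operatorname{supp}g\subset O$. The algebra $V$ is simple, because it is unitary and $V(0)=\mathbb C\mathbf 1$. It is also energy-bounded and generated by the quasi-primary vectors in $G$. Under these conditions, [CKLW, Theorem 8.1] says that $V$ is strongly local if $\mathcal A(I)$ commutes with $\mathcal A(I')$.

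Fix $a,g,f$ as in Lemma 8. Let $X$ be the closure of $a(g)$ and $H$ the closure of $T(f)$. Choose a real Schwartz function $\varphi$ with $\varphi(0)=1$ and compactly supported Fourier transform. Put $R_\varepsilon=\varphi(\varepsilon H)$.

The operator $R_\varepsilon$ is an average of the operators $e^{\mathrm i\varepsilon tH}$ over a compact range of $t$. By (F1), it preserves $\mathcal H^\infty$, and $R_\varepsilon x\to x$ in $\mathcal H^\infty$ for each $x\in\mathcal H^\infty$. By Lemma 8, $a(g)R_\varepsilon$ is bounded. Since $X$ is closed, $XR_\varepsilon$ is everywhere defined and bounded. Its adjoint agrees on $\mathcal H^\infty$ with $R_\varepsilon a(\bar g)$.

Let $b\in G$ and $\operatorname{supp}g_1\subset I'$. The operator $b(g_1)$ commutes with $T(f)$ on $\mathcal H^\infty$. Differentiating $e^{-\mathrm itH}b(g_1)e^{\mathrm itH}x$ shows that it commutes there with $e^{\mathrm itH}$, and hence with $R_\varepsilon$. Thus $XR_\varepsilon$ and its adjoint preserve $\mathcal H^\infty$ and commute there with $b(g_1)$. Being bounded, they commute with the closure of $b(g_1)$. Consequently $XR_\varepsilon\in\mathcal A(I')'$.

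Now take $B\in\mathcal A(I')$ and $x\in\mathcal H^\infty$. As $\varepsilon\to0$,
$$R_\varepsilon Bx\to Bx,\qquad XR_\varepsilon Bx=BXR_\varepsilon x\to BXx .$$
So $Bx\in D(X)$ and $XBx=BXx$. Since $\mathcal H^\infty$ is a core for $X$, we get $BX\subset XB$ for all $B\in\mathcal A(I')$. Hence $X$ is affiliated with $\mathcal A(I')'$, and $\mathcal A(I)\subset\mathcal A(I')'$. This proves Theorem 2. ∎

## 6. Every genus: proof of Theorem 1(b) and (c)

We have $\|\iota_{j,n}\|^2=\dim M_j(n)$. So if $w$ is tame, the coefficient of $q_1^{n_1}\cdots q_J^{n_J}$ in $\mathcal S\phi(w)$ is bounded by
$$C\prod_j\dim M_j(n_j)^{1/2}\,(s_jt_j)^{-n_j}$$
for any fixed $s_j<r_j$ and $t_j<\rho_j$. By Proposition 5(iii), $\mathcal S\phi(w)$ then converges absolutely for $|q_j|<r_j\rho_j$. By Gui's theorem, it suffices in both (b) and (c) to show that every $w$ is tame.

### Proof of (b)

We use the following theorem, written with the change-of-coordinate operators $\mathcal U$ of [G1].

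**Theorem (Henriques–Tener).** *Let $V$ be a simple, strongly local unitary VOA. Let $f_1,\dots,f_m$ be holomorphic embeddings of the closed unit disc into the open unit disc, with disjoint images. Put $z_i=f_i(0)$. Then the map*
$$v^1\otimes\dots\otimes v^m\longmapsto Y\big(\mathcal U(f_1-z_1)v^1,z_1\big)\cdots Y\big(\mathcal U(f_m-z_m)v^m,z_m\big)\mathbf 1,$$
*defined by analytic continuation in the $z_i$, extends to a bounded operator $\mathcal H^{\otimes m}\to\mathcal H$.*

The bounded operator is given by [HT2, Theorem A], applied to the conformal net of $V$. It is compatible with point insertions by [HT2, Appendix A]. Point insertions are the products of vertex operators of $V$, by the construction in [HT1] and [HT1, Theorem B]. By Theorem 2, this result applies to our $V$.

Identify $V$ with its contragredient through the invariant bilinear form. This identification is isometric. By [G1, Corollary 7.5] and the description of two-point blocks in Section 3, the space of blocks on a sphere with all modules equal to $V$ is $\operatorname{End}_V(V)=\mathbb C$. Hence $\phi$ is a multiple of the product, over the components of $\widetilde C$, of the vacuum correlation functions.

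Fix $s_j<r_j$ and $t_j<\rho_j$. Take the closed discs $\{|\xi_j|\le s_j\}$ and $\{|\varpi_j|\le t_j\}$, together with small closed coordinate discs about the $x_i$. These discs are disjoint. On each sphere, choose a global coordinate in which they all lie in the open unit disc.

Apply the Henriques–Tener theorem on each sphere and pair the result with $\mathbf 1$. For each fixed $w$, this shows that
$$\bigotimes_j(v'_j\otimes v''_j)\longmapsto\phi\Big(w\otimes\bigotimes_j\big(s_j^{L_0}v'_j\otimes t_j^{L_0}v''_j\big)\Big)$$
is a bounded functional on $\mathcal H^{\otimes2J}$. Thus $w$ is tame. ∎

### Proof of (c)

Tame vectors form a subspace, so it suffices to show that this subspace is stable under modes. Let $w$ be tame, let $u\in V(d)$, and let $w'$ be obtained by applying $u_{(p)}$ to the $i$-th factor of $w$.

Choose a sewing point $y$ on the component containing $x_i$. Let $\mathscr V^{\le d}$ be the finite-rank subbundle of weights at most $d$ in the sheaf of VOAs. By Serre vanishing, there is a meromorphic section $\tau$ of $\mathscr V^{\le d}\otimes\omega_{\widetilde C}$ with these properties:

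* its poles lie in $\{x_i,y\}$;
* its expansion at $x_i$ is $u\,z^p\,dz$, and its expansions at the other points $x_1,\dots,x_k$ are zero, up to terms of such high order that they annihilate $w$.

Invariance of $\phi$ gives $\phi(w'\otimes\cdot)=-\phi(w\otimes\tau\,\cdot)$, where $\tau$ acts by the sum of its actions at the sewing points.

At $x_j'$, the section $\tau$ acts by a finite sum of series $\sum_{l\ge-l_0}c_lb_l$ with $b\in V$. It is holomorphic on the punctured sewing disc, so $|c_l|\le Cs_j^{-l}$ for each $s_j<r_j$. By Corollary 6 and tameness of $w$, the contribution of this point to $\|\phi_{w'}\|_{\mathbf m,\mathbf n}$ is at most
$$C\sum_{l=-l_0}^{m_j}s_j^{-l}\,(m_j+2)^\kappa\,s_j^{\,l}\prod_es_e^{-m_e}t_e^{-n_e}\ \le\ C(m_j+2)^{\kappa+1}\prod_es_e^{-m_e}t_e^{-n_e}.$$
The same estimate holds at $x''_j$, because modes on the contragredient are transposes of modes on $M_j$. The numbers $s_e<r_e$ and $t_e<\rho_e$ are arbitrary, so the polynomial factors can be absorbed. Thus $w'$ is tame. ∎

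## 7. Counterexamples: proof of Theorem 3

### Finite generation is needed in (a)

Let $V_0$ be the Heisenberg VOA with orthonormal currents $J^1,J^2$. For $n\ge1$, let $F_n$ be the Fock module with charges $\big(n!,\sqrt{2n-(n!)^2}\big)\in\mathbb C^2$. Its lowest weight is $n$.

The square-zero extension $V=V_0\oplus\bigoplus_{n\ge1}F_n$ is a VOA [Li], with $V(0)=\mathbb C\mathbf 1$. We have $\operatorname{tr}_{V(n)}J^1_0\ge n!$. So $\operatorname{tr}_VY(J^1,z)q^{L_0}$ diverges for every $q\ne0$.

Viewed as a cyclic module over itself, $V$ shows that the assumption on the algebra is needed. Viewed as a $V_0$-module, it shows that the assumption on the module is needed.

### Unitarity is needed in (b)

Let $V_c$ be the universal Virasoro VOA, with invariant bilinear form $B$ normalized by $B(\mathbf 1,\mathbf 1)=1$. We use the following facts; see [W].

The algebra $V_c$ is simple and self-dual unless
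$$c=c_{p,p'}=1-\frac{6(p-p')^2}{pp'}\qquad\text{with coprime }p,p'\ge2 .$$
At $c=c_{p,p'}$, the radical of $B$ is an ideal generated by a singular vector $\chi$ of weight $n=(p-1)(p'-1)$, and $\chi$ spans its weight $n$ part. The mode $\chi_0$ acts on a highest weight vector of weight $h$ by a polynomial in $h$. The roots of this polynomial are the minimal model weights, which are at most $(p-2)(p'-2)/4<n$. In particular, $\chi_0\chi=\mu\chi$ with $\mu\ne0$.

Take two spheres with sewing points $0,1,\infty$ and coordinates $z,z-1,1/z$. Sew each point to its copy on the other sphere. Insert $\mathbf 1$ at one further point on each sphere. The coefficient of $(q_1q_2q_3)^n$ in the resulting genus-two series is
$$Z_n(c)=\sum_{i,j,k}\frac{C_{ijk}^2}{B(e_i,e_i)B(e_j,e_j)B(e_k,e_k)},\qquad C_{ijk}=B\big(e_i,(e_j)_0e_k\big),$$
where $(e_i)$ is any orthogonal basis of $V_c(n)$. This is a rational function of $c$.

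We claim that $Z_n$ has a pole at $c_{p,p'}$ when $n=(p-1)(p'-1)$. Work over the ring $\mathcal O$ of rational functions regular at $c_{p,p'}$. Choose an orthogonal basis in which $e_1$ specializes to $\chi$ and $B(e_i,e_i)$ is a unit for $i>1$. Then $\beta=B(e_1,e_1)$ is a nonzero function that vanishes at $c_{p,p'}$. We have:

* $C_{1jk}$ and $C_{ij1}$ lie in $\beta\mathcal O$, by orthogonality and invariance of $B$;
* $C_{i1k}$ vanishes at $c_{p,p'}$, because the radical is an ideal;
* $C_{111}/\beta$ takes the value $\mu$ at $c_{p,p'}$.

So in $\beta Z_n$, every term with $(i,j,k)\ne(1,1,1)$ vanishes at $c_{p,p'}$. The remaining term takes the value $\mu^2\ne0$. This proves the claim.

The numbers $c_{p,p'}$ are dense in $(-\infty,1)$. For each $m$, consider the set of $c<1$ such that $|Z_n(c)|>n!$ for some $n\ge m$. It contains a punctured neighbourhood of all but finitely many $c_{p,p'}$, and hence a dense open set.

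By Baire's theorem, there is $c<1$, different from every $c_{p,p'}$, with $|Z_n(c)|>n!$ for infinitely many $n$. For this $c$, the algebra $V_c$ is simple, self-dual and strongly generated by one vector. Its genus-two series converges absolutely at no point with $q_1q_2q_3\ne0$.

### Spheres are needed in (b)

Take $V=V_c$ with $c>1$, which is unitary. For real $h$, let $M(c,h)$ be the Verma module. By Theorem 1(a) and [G1, Theorem 5.5],
$$\psi_h(v)=\operatorname{tr}_{M(c,h)}Y(v,1)\,2^{-\widetilde L_0}$$
is a conformal block on the torus $\mathbb C^\times/2^{\mathbb Z}$. It is real on the real span of the Virasoro monomials.

The function $h\mapsto\psi_h(L_{-2}^m\mathbf 1)$ is a polynomial of degree exactly $m$. Indeed, in a PBW basis each $L_n$ has degree at most one in $h$, and degree zero if $n<0$. So only the term $L_0^m$ of the zero mode contributes to $h^m$. It follows that the space of real blocks on this torus is infinite-dimensional.

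We can therefore choose real blocks $\psi^1,\psi^2,\dots$ whose first nonzero components lie in weights $n_1<n_2<\cdots$. Any real combination $\psi=\sum_it_i\psi^i$ is a finite sum on each vector, so it is a block. Choose the $t_i$ successively so that $\|\psi|_{V(n_i)}\|\ge n_i!$.

Propagate $\psi$ to one further point, insert $\mathbf 1$ there, and sew two copies along the original point. The result is $\sum_n\|\psi|_{V(n)}\|^2q^n$, which diverges for every $q\ne0$. ∎

## References

[AK] T. Arakawa, K. Kawasetsu, *Quasi-lisse vertex algebras and modular linear differential equations*, arXiv:1610.05865.

[BS] D. Buchholz, H. Schulz-Mirbach, *Haag duality in conformal quantum field theory*, Rev. Math. Phys. 2 (1990).

[CKLW] S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, *From vertex operator algebras to conformal nets and back*, Mem. Amer. Math. Soc. 254 (2018).

[CTW] S. Carpi, Y. Tanimoto, M. Weiner, *Local energy bounds and strong locality in chiral CFT*, Comm. Math. Phys. 390 (2022).

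[FH] C. Fewster, S. Hollands, *Quantum energy inequalities in two-dimensional conformal field theory*, Rev. Math. Phys. 17 (2005).

[G1] B. Gui, *Sewing and propagation of conformal blocks*, arXiv:2110.04774.

[G2] B. Gui, *Convergence of sewing conformal blocks*, arXiv:2011.07450.

[GZ] B. Gui, H. Zhang, *Analytic conformal blocks of $C_2$-cofinite vertex operator algebras II*, arXiv:2411.07707.

[HLZ] L. Hou, S. Li, Y. Zhu, *Affine vertex operator algebras and correlation functions on elliptic curves*, arXiv:2611.16453.

[HT1] A. Henriques, J. Tener, *Every conformal net has an associated unitary VOA*, arXiv:2507.20735.

[HT2] A. Henriques, J. Tener, *A genus zero functorial CFT associated to the vacuum sector of a conformal net*, arXiv:2608.24437.

[HT3] A. Henriques, J. Tener, *Integrable VOAs*, arXiv:2612.14770.

[Hu] Y.-Z. Huang, *Convergence in conformal field theory*, arXiv:2204.04409.

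[KL] M. Karel, H. Li, *Certain generating subspaces for vertex operator algebras*, J. Algebra 217 (1999).

[KMP] V. Kac, P. Möseneder Frajria, P. Papi, *On unitary vertex operator algebras*, arXiv:2610.29878.

[Li] H. Li, *Symmetric invariant bilinear forms on vertex operator algebras*, J. Pure Appl. Algebra 96 (1994).

[Lv] *Virasoro conformal blocks and modular functor from Liouville CFT*, arXiv:2610.03540.

[QL] *Modular invariance of characters of quasi-lisse vertex algebras*, arXiv:2605.29921.

[TL] V. Toledano Laredo, *Integrating unitary representations of infinite-dimensional Lie groups*, J. Funct. Anal. 161 (1999).

[W] W. Wang, *Rationality of Virasoro vertex operator algebras*, Int. Math. Res. Not. (1993).

[Z] Y. Zhu, *Modular invariance of characters of vertex operator algebras*, J. Amer. Math. Soc. 9 (1996).
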